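\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\TT}{\mathbb T}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\KL}{KL}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Spectral gap in the lattice $\mathcal O(n)$-model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ginzburg--Landau dynamics of the nearest-neighbour $\mathcal O(n)$-model on $d$-dimensional tori satisfies a logarithmic Sobolev inequality, uniformly in the volume, in every non-zero magnetic field. This holds for all $n\ge2$, all $d$ and all temperatures. At zero field and for $n\le4$, which includes the Heisenberg model, we show that the spectral gap remains open if and only if the susceptibility is finite. Both results come from a criterion that requires decay of correlations only on average, and only for one coordinate of the spin at a time.
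\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{$\mathcal O(n)$-model}
This article concerns the Ginzburg--Landau, or Langevin, dynamics of the $\mathcal O(n)$-model on the torus $\TT=(\ZZ/N\ZZ)^d$, with $N\ge3$ and $n\ge2$. A configuration $\sigma:\TT\to\mathbb S^{n-1}$ has energy
\begin{equation}\label{eq:H}
H(\sigma)=\tfrac12\sum_{x\sim y}|\sigma_x-\sigma_y|^2-\frac1\beta\sum_{x\in\TT}h\cdot\sigma_x ,
\end{equation}
where the first sum runs over the edges and $h\in\RR^n$ is a magnetic field. The dynamics is reversible for the Gibbs measure $d\rho_N\propto e^{-\beta H}$. We ask for which $\beta$ and $h$ its spectral gap $\lambda_N$, defined in Section \ref{sec:model}, stays bounded away from zero as $N\to\infty$.

\subsection{State of the art and motivation}
Becker and Menegaki \cite{BM} studied this question on the complete graph, as an approximation to high-dimensional tori. For $n\ge2$, their results and those of Bauerschmidt and Bodineau \cite{BB} give a complete picture. If $h\ne0$, the gap remains open at every temperature. If $h=0$, it remains open exactly above the critical temperature.

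On the lattice, this picture is known for the Ising model. The proofs use the monotonicity of the dynamics \cite{MO}, or the inequality of Ding, Song and Sun \cite{DSS,BD}, which bounds the covariances in an arbitrary field by those at zero field. For $n\ge2$ the dynamics is not monotone, and a non-constant field can create order that is absent at zero field \cite{CR}. Accordingly, the general bounds for $n\ge2$ are high-temperature results. The condition $4d\beta<n$ of \cite{BB} was improved in \cite{AKV}, and Leake and Li \cite{LL} recently reached the mean-field threshold $2d\beta<n$ for the heat-bath dynamics. Large fields are covered by Dobrushin's condition.

Our main result removes all restrictions on the temperature, the strength of the field and the number of components.

\begin{theo}[Spectral gap--Lattice $\mathcal O(n)$-models, $h\neq0$]\label{theo:1}
Let $d\ge1$, $n\ge2$, $\beta>0$ and $h\in\RR^n\setminus\{0\}$. There is $C=C(d,n,\beta,h)$ such that, for all $N$ and all smooth $f$,
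\begin{equation}\label{eq:LSI}
\Ent_{\rho_N}(f^2)\le C\sum_{x\in\TT}\big\|\nabla^{(x)}f\big\|^2_{L^2(\rho_N)} .
\end{equation}
In particular, $\inf_N\lambda_N>0$.
\end{theo}

At zero field, let $\chi_N=\sum_y\EE_{\rho_N}(\sigma_0\cdot\sigma_y)$ be the susceptibility of the torus. An \emph{infinite-volume two-point function} is a pointwise limit $G(y)$ of $\EE(\sigma_0\cdot\sigma_y)$ along a growing sequence of tori, or of centred boxes with free boundary condition.

\begin{theo}[Spectral gap--Lattice $\mathcal O(n)$-models, $h=0$, $n\le4$]\label{theo:2}
Let $d\ge1$, $n\in\{2,3,4\}$, $\beta>0$ and $h=0$. The following are equivalent:
\begin{itemize}
\item[(a)] some infinite-volume two-point function is summable;
\item[(b)] $\sup_N\chi_N<\infty$;
\item[(c)] $\inf_N\lambda_N>0$;
\item[(d)] the inequality \eqref{eq:LSI} holds with a constant independent of $N$.
\end{itemize}
If they fail, then $\lambda_N\le n/(\beta\chi_N)\to0$.
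\end{theo}

For $n\le4$, the two theorems determine exactly when the gap remains open, and the answer is the same as on the complete graph. The proofs also give the following.

\begin{corr}\label{cor}
Assume that $h\neq0$, or that $h=0$, $n\le4$ and \emph{(a)} holds. Then the entropy inequality \eqref{eq:AT} for the heat-bath dynamics holds uniformly in $N$. The model on $\ZZ^d$ has exactly one Gibbs measure, and this measure satisfies \eqref{eq:LSI} for smooth local functions.
\end{corr}

Three things are left open. We do not treat $h=0$ for $n\ge5$, where Ginibre's inequality is not available to us. We do not determine the rate at which the gap closes. Our constants are also far from optimal near the transition.

\smallskip
The classical route to \eqref{eq:LSI} is strong spatial mixing \cite{SZ}, which concerns the worst boundary condition. We avoid it. We write a spin as a list of coordinates, such as its transverse part and the sign of its longitudinal part. We then show that it suffices to control each coordinate given the earlier ones, on average over the equilibrium measure (Proposition \ref{prop:crit}). Yin and Khemani \cite{YK} have also recently obtained spectral gaps beyond strong spatial mixing, with an application to the Potts model. We do not use their results.

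Several ingredients come from earlier work. The passage from a coupling to entropy contraction adapts an argument of Caputo, M\"unch and Salez \cite{CMS}. An averaging by monotonicity related to Lemma \ref{lem:mono} appears in \cite{EEGP}. For $h\ne0$ we derive decay of correlations from a Lee--Yang theorem, as in \cite{PL,FR}. The published versions of that theorem that we know cover $n\le3$, see \cite{LS}, and certain models on a chain \cite{Ko}, so we include a proof for all $n$. For $h=0$, the splitting of the components goes back to Dunlop \cite{Du}, its FKG property for $n=3$ to Campbell and Chayes \cite{CC}, and the finite-size criterion to Aizenman and Simon \cite{AS}. D'Alimonte and Lammers \cite{DL} used a related monotone representation to prove analyticity in the disordered phase of the XY model.

\subsection{Organization of the article}
\begin{itemize}
\item Section \ref{sec:model} defines the dynamics and recalls standard inequalities.
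\item Section \ref{sec:crit} proves the criterion.
\item Section \ref{sec:field} treats non-zero fields and proves Theorem \ref{theo:1}.
\item Section \ref{sec:zero} treats zero field and proves Theorem \ref{theo:2} and Corollary \ref{cor}.
\item The appendix contains the Lee--Yang theorem.
\end{itemize}

\smallskip\noindent\textbf{Notation.}
We write $[m]=\{1,\dots,m\}$ and $\sigma_x=(\sigma^1_x,\sigma^\perp_x)$. Distances between sites are in the $\ell^\infty$ norm, $B_\ell(x)$ is the box of radius $\ell$, and $S^r=\{x:\dist(x,S)\le r\}$. Relative entropy is denoted by $\KL$. The constants $c,C>0$ depend on $d,n,\beta,h$, but never on $N$ or $\ell$. A quantity is \emph{negligible} if it is at most $Ce^{-\ell^c}$. This property is preserved by positive powers and by factors polynomial in $\ell$.

\section{The lattice $\mathcal O(n)$-model}\label{sec:model}

After a rotation the field is $he_1$ with $h\ge0$. Then $\rho_N$ has density proportional to
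\[
\exp\Big(\beta\sum_{x\sim y}\sigma_x\cdot\sigma_y+h\sum_x\sigma_x^1\Big)
\]
with respect to the product of uniform measures. Let $\nabla^{(x)}$ and $\Delta^{(x)}$ be the spherical gradient and Laplacian in $\sigma_x$. The generator and its spectral gap are
\[
L=\sum_x\big(\beta^{-1}\Delta^{(x)}-\nabla^{(x)}H\cdot\nabla^{(x)}\big),\qquad
\lambda_N=\inf_f\frac{\beta^{-1}\sum_x\|\nabla^{(x)}f\|^2_{L^2(\rho_N)}}{\Var_{\rho_N}(f)} .
\]
By linearization, \eqref{eq:LSI} implies $\lambda_N\ge2/(\beta C)$.

For $f\ge0$ let $\Ent f=\EE(f\log f)-\EE f\log\EE f$. For $S\subset\TT$, let $\EE_S$ be the conditional expectation given the spins outside $S$, and put $\Ent_Sf=\Ent f-\Ent(\EE_Sf)$. We will prove
\begin{equation}\label{eq:AT}
\Ent f\le C\sum_{x\in\TT}\Ent_{x}f .
\end{equation}
The conditional law of one spin has a density bounded above and below. By the Holley--Stroock perturbation principle \cite{HS}, it satisfies a logarithmic Sobolev inequality with a uniform constant. Hence \eqref{eq:AT} implies \eqref{eq:LSI}. The same principle, applied to the tensorization of entropy for product measures, gives
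\begin{equation}\label{eq:HS}
\Ent_Sf\le e^{C|S|}\sum_{x\in S}\Ent_xf .
\end{equation}

We use two correlation inequalities.

\smallskip\noindent\textbf{FKG inequality} \cite{KR}.
Call a measure on a product of intervals, or of copies of $\{\pm1\}$, an \emph{FKG measure} if it has a positive density $p$ with respect to a product measure, and $p(a\vee b)p(a\wedge b)\ge p(a)p(b)$. For smooth $p$, this means that the mixed second derivatives of $\log p$ are non-negative. Under an FKG measure, increasing functions are positively correlated. This remains true after some coordinates are fixed, and the conditional expectation of an increasing function is increasing in the fixed coordinates.

\smallskip\noindent\textbf{Griffiths--Ginibre inequality} \cite{Gi}.
Consider spins $\xi_y$ in $\mathbb S^0$ or $\mathbb S^1$ on a finite graph, with non-negative couplings and with fields that are non-negative multiples of one vector $e$. Then the functions $\xi_y\cdot\xi_z$ and $\xi_y\cdot e$ have non-negative expectations and non-negative covariances. Their expectations therefore increase with the couplings and the fields.

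\section{Layered measures and a criterion for the spectral gap}\label{sec:crit}

\subsection{Layered mixing}
In this section the spin $X_x$ takes values in a product $E_1\times\dots\times E_m$ of compact metric spaces, which carries a product probability measure $\alpha_1\otimes\dots\otimes\alpha_m$. The measure $\mu$ has density proportional to
\[
\exp\Big(\sum_xw(X_x)+\sum_{x\sim y}w'(X_x,X_y)\Big),
\]
where $w$ and $w'$ are continuous and independent of $N$. Let $C_0\ge1$ bound the change of the exponent when one spin is changed. Inequality \eqref{eq:HS} holds in this setting as well.

A \emph{coordinate} is a pair $v=(x,j)\in\TT\times[m]$, and $j$ is its \emph{layer}. For a set $A$ of coordinates, $\mu_A$ is the density of $X_A$, and $p_v(\cdot\,|X_A)$ is the conditional density of $X_v$. The latter lies between $e^{-C_0}$ and $e^{C_0}$. We identify a set $S$ of sites with $S\times[m]$. The \emph{support} of $A$ is the set of sites that occur in $A$.

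Given $\ell$, $v=(x,j)$, $B=B_\ell(x)$ and $F\subset B\setminus\{x\}$, define
\[
P=\big(B\times[j-1]\big)\cup\big(F\times\{j\}\big),\qquad O=B^c\times[j],
\]
and
\begin{equation}\label{eq:delta}
\delta_{v,F}(X_P)=\sup_{\eta,\eta'}\ \sup_{t\in E_j}\ \log\frac{p_v(t\,|X_P,X_O=\eta)}{p_v(t\,|X_P,X_O=\eta')}\in[0,2C_0].
\end{equation}
No coordinate of a layer above $j$ is fixed in \eqref{eq:delta}.

\begin{defi}[Layered mixing]
The measures $\mu$ are \emph{layered mixing} if there is a negligible $\varepsilon=\varepsilon(\ell)$ such that $\EE_\mu\delta_{v,F}\le\varepsilon$ for all $N\ge4\ell$ and all $v$ and $F$.
\end{defi}

\begin{prop}\label{prop:crit}
Layered mixing implies \eqref{eq:AT}, with a constant independent of $N$.
\end{prop}

We assume layered mixing until the end of Subsection \ref{ss:proof}.

\subsection{Staircases}
Fix $\ell$. Order the coordinates first by layer, and then by a fixed order of the sites. A set $A$ of coordinates is a \emph{staircase} if $(x,j)\in A$ implies $B_\ell(x)\times[j-1]\subset A$. Unions and intersections of staircases are staircases. For $S\subset\TT$, the set
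\[
\widehat S=\{(x,j):\dist(x,S)\le(m-j)\ell\}
\]
is a staircase that contains $S$.

Let $A$ be a staircase and $v=(x,j)\in A$. Let $F$ be the set of $y\in B_\ell(x)$ such that $(y,j)$ lies in $A$ and precedes $v$. Write $P^A_v$ and $\delta^A_v$ for the corresponding $P$ and $\delta_{v,F}$, and put $\delta^A=\sum_{v\in A}\delta^A_v$. The set $A_{<v}$ of coordinates of $A$ that precede $v$ consists of $P^A_v$ and a subset of $O$. Both densities in the next formula are therefore averages over $\eta$ of the densities in \eqref{eq:delta}, so that
\begin{equation}\label{eq:local}
\big|\log p_v(\cdot\,|X_{A_{<v}})-\log p_v(\cdot\,|X_{P^A_v})\big|\le\delta^A_v .
\end{equation}

Call $\varphi_x$ a \emph{defect at $x$} if it takes values in $[0,1]$, depends only on $X_{B_\ell(x)}$, and satisfies $\EE\varphi_x\le\varepsilon$.

\begin{lemm}\label{lem:stair}
\emph{(i)} Let $A,U,U'$ be staircases such that the supports of $U$ and $U'$ are at distance greater than $2\ell$. There are defects $\varphi_x$, indexed by the sites within distance $\ell$ of these two supports, such that
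\[
\log\frac{\mu_{A\cup U\cup U'}\,\mu_A}{\mu_{A\cup U}\,\mu_{A\cup U'}}\le4\delta^A+8mC_0\sum_x\varphi_x .
\]
\emph{(ii)} Let $K=((4m+2)\ell+1)^d$. Any defects $\varphi_x$, $x\in S$, satisfy
\[
\log\EE\exp\Big(K^{-1}\sum_{x\in S}\varphi_x\Big)\le C|S|\ell^d\varepsilon .
\]
\end{lemm}

\begin{proof}
(i) Write each of the four densities as an ordered product of conditional densities, and apply \eqref{eq:local}. For $v=(x,j)$, the box $B_\ell(x)$ misses the support of $U$ or that of $U'$. The local factors $p_v(X_v|X_{P})$ therefore cancel in pairs. If $B_\ell(x)$ misses both supports, the error at $v$ is at most $4\delta^A_v$. At any other site $x$, the error is a sum of at most $4m$ functions $\delta_{(x,j),F}$. We let $\varphi_x$ be this sum divided by $8mC_0$.

(ii) By greedy colouring, $S$ splits into $K$ classes, each with mutual distances greater than $(2m+1)\ell$. By convexity of the exponential, it suffices to bound $\EE\prod_x(1+\psi_x)$ over one class, where $\psi_x=e^{\varphi_x}-1\in[0,2]$. The function $\psi_x$ depends only on the coordinates in the staircase $A_x=\widehat{B_\ell(x)}$. The supports of the $A_x$ are more than $\ell$ apart.

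Let $v$ be the last coordinate of $A=\bigcup A_x$, say $v\in A_x$. As in \eqref{eq:local}, the laws of $X_v$ given $X_{A\setminus v}$ and given $X_{A_x\setminus v}$ are at total variation distance at most $\delta_v^{A_x}$. Hence
\[
\EE(\psi_x|X_{A\setminus v})\le\psi_x':=\min\big\{2,\ \EE(\psi_x|X_{A_x\setminus v})+2\delta^{A_x}_v\big\}.
\]
The function $\psi_x'$ depends only on the staircase $A_x\setminus v$, and $\EE\psi_x'\le\EE\psi_x+2\varepsilon$. The other factors do not involve $X_v$. Removing all coordinates in this way gives the bound $\prod_x(1+2\varepsilon+2|A_x|\varepsilon)$.
\end{proof}

\subsection{The influence of a boundary condition}
The next lemma allows an arbitrary boundary condition on all layers. The price is that the coordinates fixed in the interior must form a staircase and take typical values.

\begin{lemm}\label{lem:infl}
There is $R=R(\ell)\le C\ell^{d+2}$ with the following property. Fix $k\ge1$. Let $D\subset\TT$ with $|D|\le\ell^k$, let $\Lambda=D^R$, and let $A$ be a staircase. For a configuration $\tau$ on $\Lambda^c$, let $\nu^\tau$ be the law of $X_\Lambda$ given $X_{A\cap\Lambda}$ and $X_{\Lambda^c}=\tau$. Put
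\[
\Theta(X_{A\cap\Lambda})=\sup_{\tau,\tau'}\big\|\nu^\tau_D-\nu^{\tau'}_D\big\|_{\rm TV}.
\]
Then $\EE\Theta$ is negligible, uniformly in $N\ge4\ell$, $D$ and $A$.
\end{lemm}

\begin{proof}
Put $b=(4m+3)\ell$, $J=\lceil16mC_0K\rceil$ and $R=\ell Jb$. We may assume $\Lambda\ne\TT$. We may also replace $A$ by $A\cap\widehat\Lambda$, whose size is polynomial in $\ell$. Fix $X_A$ and $\tau$, and write $\nu=\nu^\tau$ and $\mu'=\mu(\cdot\,|X_A)$. For $0\le r\le R$, let
\[
\mathcal H(r)=\KL(\nu_{D^r}|\mu'_{D^r}).
\]
This function is non-decreasing, and $\mathcal H(R)\le2C_0|\Lambda|$. Let $S_r=\{x:\dist(x,D)=r\}$. Given the spins on $S_r$, the measures $\nu$ and $\mu'$ have the same conditional law on $D^{r-1}$. Hence $\mathcal H(r)=\KL(\nu_{S_r}|\mu'_{S_r})$.

For $0\le i<\ell J$, put $U'=\widehat{S}_{ib+m\ell}$ and $U=\widehat{S}_{ib+(3m+1)\ell}$. Their supports are at least $3\ell$ apart, and $U$ contains a full shell that surrounds $U'$. Therefore
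\[
\KL(\nu_{U\cup U'}|\mu'_{U\cup U'})=\KL(\nu_U|\mu'_U).
\]
Relative entropy with respect to a product measure is superadditive, so
\[
\KL(\nu_{U\cup U'}|\mu'_U\otimes\mu'_{U'})\ge\KL(\nu_U|\mu'_U)+\KL(\nu_{U'}|\mu'_{U'}).
\]
Subtracting the two relations and using Lemma \ref{lem:stair}(i), we obtain
\begin{equation}\label{eq:shell}
\mathcal H(ib)\le\KL(\nu_{U'}|\mu'_{U'})\le\EE_\nu\log\frac{d\mu'_{U\cup U'}}{d(\mu'_U\otimes\mu'_{U'})}\le4\delta^A+8mC_0\,\EE_\nu\Phi_i .
\end{equation}
Here $\Phi_i$ is a sum of defects at sites $x$ with $ib\le\dist(x,D)<(i+1)b$, and it depends only on the spins in $D^{(i+1)b}$. Define
\[
\Xi=\log\EE_{\mu'}\exp\Big(K^{-1}\sum_{i<\ell J}\Phi_i\Big)\ge0 .
\]
This is a function of $X_A$ that does not depend on $\tau$. Its mean is negligible, by Jensen's inequality and Lemma \ref{lem:stair}(ii). The variational formula for relative entropy gives
\[
K^{-1}\sum_{a\le i<a+J}\EE_\nu\Phi_i\le\mathcal H((a+J)b)+\Xi .
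\]
Averaging \eqref{eq:shell} over $a\le i<a+J$ thus yields
\[
\mathcal H(ab)\le\tfrac12\mathcal H((a+J)b)+\tfrac12\Xi+4\delta^A .
\]
After $\ell$ iterations we find $\mathcal H(0)\le2^{1-\ell}C_0|\Lambda|+\Xi+8\delta^A$, for every $\tau$. Pinsker's inequality concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:crit}}\label{ss:proof}
Let $M=4(d+1)(R+m\ell)$, where $\ell$ will be large and fixed. By \eqref{eq:HS}, we may assume $N\ge2(d+1)M$.

\smallskip\noindent\emph{Step 1: A sweep of block updates.}
Mark points on $\ZZ/N\ZZ$ so that consecutive gaps lie in $[M,2M]$ and the number of points is a multiple of $d+1$. Colour them cyclically with $0,\dots,d$. Let $G_k\subset\TT$ be the set of sites having a Cartesian coordinate of colour $k$. The components of $\TT\setminus G_k$ are boxes of side at most $2(d+1)M$, which we call \emph{cells}. Put
\[
\Pi_k=\EE(\,\cdot\,|X_{\widehat G_k}),\qquad Q=\Pi_0\Pi_1\cdots\Pi_d,\qquad Q^*=\Pi_d\cdots\Pi_0 .
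\]
The Markov kernel $\Pi_k$ resamples the coordinates outside $\widehat G_k$, independently in each cell. The update of a cell depends only on the coordinates of $\widehat G_k$ in or next to that cell.

Let $\|\phi\|$ be the largest change of a function $\phi$ when one spin is changed. Put $M'=2(d+1)M+R+1$ and $K_1=(2(d+1)M'+1)^d$. Start two copies of a sweep from configurations that differ at one site, and update a cell identically whenever the two copies have the same data for it. The final configurations then differ at no more than $K_1$ sites. Hence
\begin{equation}\label{eq:cone}
\|\log Q^*e^\phi\|\le K_1\|\phi\| .
\end{equation}

\smallskip\noindent\emph{Step 2: The sweep contracts.}
We show that, for a negligible $\kappa$,
\begin{equation}\label{eq:contr}
\|Q\phi\|\le\kappa\|\phi\| .
\end{equation}
Define $Z_0=\TT$ and $Z_{k+1}=(Z_k\cap G_k^{m\ell})^R$. A point of $Z_{d+1}$ is within distance $M/4$ of each of the $d+1$ sets $G_k$. One of its $d$ Cartesian coordinates would then be within $M/4$ of two different colours, which is impossible. Thus $Z_{d+1}=\emptyset$.

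We run three copies $X,Y,Y'$ through the steps $\Pi_0,\dots,\Pi_d$. The copy $X$ starts from $\mu$, and so keeps the law $\mu$. The copies $Y$ and $Y'$ start from two configurations that differ at one site. For a cell $\mathcal C$ of step $k$, let $D=\mathcal C\setminus Z_{k+1}$. We update $X$ in $\mathcal C$, and couple the updates of $Y$ and $Y'$ to it, each optimally on $D$. If $Y$ and $Y'$ have the same data for $\mathcal C$, we give them the same update. As in Step 1, they can differ at the end only in a fixed set of $K_1$ sites.

Say that $Y$ \emph{fails} at $(k,\mathcal C)$ if it agrees with $X$ on $\widehat G_k\cap D^R$ before the step, but not on $D$ after the step. When the two copies agree on $\widehat G_k\cap D^R$, both updates on $D$ are mixtures of the measures $\nu^\tau_D$ of Lemma \ref{lem:infl}, with $A=\widehat G_k$. A failure therefore has probability at most $\EE\Theta$, which is negligible.

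Fix a site $z$, and suppose that $Y$ fails in no cell that meets $B_{(d+1)M'}(z)$. We claim that before step $k$,
\[
Y=X\quad\text{on}\quad B_{(d+1-k)M'}(z)\setminus Z_k .
\]
For $k=0$ there is nothing to prove. Let $y\in B_{(d-k)M'}(z)\setminus Z_{k+1}$. If $y\in G_k$, then $y\notin Z_k$ and $y$ is not updated. Otherwise $y\in D$ for some cell. The set $D^R$ lies in $B_{(d+1-k)M'}(z)$ and misses $Z_k\cap G_k^{m\ell}$. So the copies agree on $\widehat G_k\cap D^R$ before the step, and hence at $y$ after it. This proves the claim.

Since $Z_{d+1}=\emptyset$, we have $Y_z=X_z$ at the end, except with negligible probability. The same holds for $Y'$. The expected number of sites at which $Y$ and $Y'$ differ is therefore negligible, which gives \eqref{eq:contr}. We now fix $\ell$ so large that $4\kappa K_1\le1$.

\smallskip\noindent\emph{Step 3: Entropy contraction.}
Let $f$ be a probability density with respect to $\mu$ with $\log f$ bounded. Put
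\[
\mathcal J(f)=\Ent(Q^*f)-\tfrac12\Ent f,\qquad g=Q^*f,\qquad f'=Z^{-1}e^{2Q\log g},
\]
where $Z$ normalizes $f'$. Using the variational formula twice,
\[
\mathcal J(f)=\EE(f\,Q\log g)-\tfrac12\Ent f\le\tfrac12\log Z=\EE\big((Q^*f')\log g\big)-\tfrac12\Ent f'\le\mathcal J(f').
\]
By \eqref{eq:cone} and \eqref{eq:contr}, $\|\log f'\|\le\frac12\|\log f\|$. The iterates of $f\mapsto f'$ therefore converge uniformly to $1$, and so $\mathcal J(f)\le0$. With $f_0=f$ and $f_{k+1}=\Pi_kf_k$, this gives
\begin{equation}\label{eq:tele}
\Ent f\le2\sum_{k=0}^d\big(\Ent f_k-\Ent f_{k+1}\big)\le2\sum_{k=0}^d\Ent_{\TT\setminus G_k}f_k\le C\sum_{k=0}^d\sum_x\Ent_xf_k .
\end{equation}
The last inequality uses tensorization over the conditionally independent cells, and then \eqref{eq:HS}.

\smallskip\noindent\emph{Step 4: Return to $f$.}
Given $x$ and $k$, let $S$ consist of $x$ and the cells of step $k$ that contain $x$ or are adjacent to it. The other cells are not adjacent to $S$, so $\EE_S$ commutes with $\Pi_k$. By the data processing inequality,
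\[
\Ent_x(\Pi_kf)\le\Ent_S(\Pi_kf)=\KL(\Pi_kf\,\mu\,|\,\Pi_k\EE_Sf\,\mu)\le\Ent_Sf .
\]
By \eqref{eq:HS}, it follows that $\sum_x\Ent_xf_{k+1}\le C\sum_x\Ent_xf_k$. Inserting this in \eqref{eq:tele} proves \eqref{eq:AT}. General $f\ge0$ are treated by truncation. \qed

\subsection{Monotone layers}
Most of our layers are of one of two types.
\begin{itemize}
\item A \emph{sign}: $E_j=\{\pm1\}$ with the uniform measure. We put $g(t)=t$.
\item An \emph{angle}: $E_j=[0,\frac\pi2]$ with $d\alpha_j\propto\cos^at\,\sin^bt\,dt$, where $a,b\in\{0,1\}$, and $w,w'$ are Lipschitz in this coordinate. We put $g(t)=\sin^2t$.
\end{itemize}
In the setting of \eqref{eq:delta}, let $\pi_\eta$ be the law of $X_{B\times\{j\}}$ given $X_{B\times[j-1]}$ and $X_O=\eta$.

\begin{lemm}\label{lem:mono}
Let layer $j$ be a sign or an angle. Suppose that $\pi^\pm$ are FKG measures that depend only on $X_{B\times[j-1]}$, and that $d\pi_\eta/d\pi^-$ and $d\pi^+/d\pi_\eta$ are increasing for every $\eta$. Put $\omega=\EE_{\pi^+}g(X_v)-\EE_{\pi^-}g(X_v)$. Then $\EE\delta_{v,F}\le C(\EE\omega)^{1/8}$ for all $F$.
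\end{lemm}

\begin{proof}
Let $u^\pm=\EE_{\pi^\pm}(g(X_v)|X_{F\times\{j\}})$ and $u=u^+-u^-$. By the FKG inequality, $\pi_\eta$ lies stochastically between $\pi^-$ and $\pi^+$, also after conditioning on $X_{F\times\{j\}}$. Let $p$ and $p'$ be two of the densities in \eqref{eq:delta}. The corresponding laws of $g(X_v)$ are then at Wasserstein distance at most $u$.

For a sign, this gives $|p-p'|\le Cu$. For an angle we have $|t-t'|\le C|g(t)-g(t')|^{1/2}$, so the laws of $X_v$ are at distance at most $Cu^{1/2}$. Testing against the Lipschitz function $p-p'$ gives $\int(p-p')^2d\alpha_j\le Cu^{1/2}$. An interval of length $s$ has measure at least $cs^2$, and hence $\sup|p-p'|\le Cu^{1/8}$. In both cases $\delta_{v,F}\le Cu^{1/8}$.

The functions $u^\pm$ are increasing, so $\EE_{\pi_\eta}u\le\EE_{\pi^+}u^+-\EE_{\pi^-}u^-=\omega$. We conclude by Jensen's inequality.
\end{proof}

\section{Non-zero magnetic fields, Proof of Theorem \ref{theo:1}}\label{sec:field}

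Let $h>0$. We use two layers: the transverse part $\sigma_y^\perp$, and the sign $s_y$ of $\sigma_y^1$. They are independent under the uniform measure. We write $r_y=(1-|\sigma_y^\perp|^2)^{1/2}$, so that $\sigma_y^1=r_ys_y$.

\subsection{Decay of correlations}
A \emph{mixed system} is a model on a finite subgraph of $\ZZ^d$ or $\TT$ with spins $r_y\xi_y$ of two kinds. At a \emph{vector} site, $r_y=1$ and $\xi_y$ is uniform on $\mathbb S^{n-1}$. At an \emph{axial} site, $r_y\in[0,1]$ is fixed and $\xi_y$ is uniform on $\{\pm e_1\}$. The weight is
\[
\exp\Big(\beta\sum_{y\sim z}r_yr_z\,\xi_y\cdot\xi_z+\sum_yr_y(he_1+b_y)\cdot\xi_y\Big),
\]
where $b_y\in\RR^n$ satisfies $b_y^1\ge0$ and $|b_y|\le2d\beta$. Conditioning $\rho_N$ on some of the $\sigma_y^\perp$ produces a mixed system, in which the conditioned sites are axial.

\begin{lemm}\label{lem:decay}
Let two mixed systems contain $B_\ell(x)$ and have the same parameters there. Let $f$ be one of the functions $\xi^i_y$ or $\xi^1_y\xi^1_z$, with $y,z\in B_1(x)$. Then the expectations of $f$ in the two systems differ by at most $Ce^{-c\ell}$.
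\end{lemm}

\begin{proof}
We regard $h$ as a complex variable with $\Re h>0$. By Proposition \ref{prop:LY}, the expectation $\av f_h$ is holomorphic and $1+\lambda\av f_h\ne0$ for $0\le\lambda<1$. Hence $(2+\av f_h)^{1/2}$ has positive real part. It lies in $[1,\sqrt3]$ at $h=1$. By the Schwarz lemma, $\av f_h$ is bounded on each compact subset of the half-plane, uniformly over all mixed systems.

Next let $h$ be real and large. Given its neighbours, the spin $r_y\xi_y$ is subject to a field $he_1+O(d\beta)$. Its mean absolute deviation is $O(h^{-1/2})$ at a vector site and $O(r_ye^{-hr_y})=O(h^{-1})$ at an axial site. Changing one neighbour therefore changes the law of $\xi_y$ by $O(h^{-1/2})$ in total variation. For $h\ge h_0$, the Dobrushin coefficients at each site sum to at most $\frac12$. Dobrushin's comparison theorem \cite[Theorem 8.20]{Ge} then shows that the two expectations differ by at most $C2^{-\ell}$.

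We may take $h_0$ larger than the given field. Choose a disc with closure in the half-plane that contains the given field and the segment $[h_0,h_0+1]$. The difference of the two expectations is bounded by $C$ on the disc and by $C2^{-\ell}$ on the segment. The two-constants theorem in the slit disc gives the claim.
\end{proof}

\subsection{The transverse layer}
\begin{prop}\label{prop:trans}
For $v=(x,1)$ and every $F$, we have $\delta_{v,F}\le Ce^{-c\ell}$.
\end{prop}

\begin{proof}
Fix $\sigma^\perp$ on $F$. Let $Z_\eta(a)$ be the partition function when, in addition, $\sigma^\perp=\eta$ outside $B_\ell(x)$ and $\sigma^\perp_x=a$. The density in \eqref{eq:delta} is $Z_\eta(a)/\int Z_\eta\,d\alpha_1$. Move the point $(r_x,a)$ at unit speed along a great circle in the upper hemisphere. Then
\[
\frac{d}{dt}\log Z_\eta(a)=\dot r_x\Big\langle s_x\Big(h+\beta\sum_{y\sim x}\sigma_y^1\Big)\Big\rangle+\beta\,\dot a\cdot\sum_{y\sim x}\av{\sigma_y^\perp},
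\]
where the expectations are taken in a mixed system. The systems for $\eta$ and $\eta'$ have the same parameters on $B_{\ell-1}(x)$. By Lemma \ref{lem:decay}, the two derivatives differ by at most $Ce^{-c\ell}$. Hence $\log(Z_\eta/Z_{\eta'})$ has oscillation at most $Ce^{-c\ell}$.
\end{proof}

\subsection{The longitudinal sign}
Given all transverse parts, the signs form an Ising model with couplings $J_{yz}=\beta r_yr_z$ and fields $hr_y$. Write $B_q=B_q(x)$. Let $\av\cdot_q^\pm$ be this model in $B_q$ with boundary spins $\pm1$ of length one, and let $\av\cdot^0_q$ be the model with free boundary condition. The measures $\pi^\pm=\av\cdot^\pm_\ell$ satisfy the assumptions of Lemma \ref{lem:mono}.

\begin{prop}\label{prop:sign}
The difference $\av{s_x}^+_\ell-\av{s_x}^-_\ell$ is negligible, uniformly in the lengths $r_y\in[0,1]$.
\end{prop}

\begin{proof}
Let $\ell'=\lfloor\ell/2\rfloor$. Lemma \ref{lem:decay} gives $\av{s_x}^+_\ell-\av{s_x}^0_{\ell'}\le Ce^{-c\ell}$. The minus boundary condition is not a mixed system, and we treat it with the random-cluster representation.

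For a set $\gamma$ of open edges, let $\mathcal K$ be the set of sites of $B_\ell$ that are connected to the boundary. Write $r(S)=\sum_{y\in S}r_y$. The weight of $\gamma$ is
\[
W(\gamma)=\prod_{e\in\gamma}(e^{2J_e}-1)\;e^{-hr(\mathcal K)}\prod_S2\cosh(hr(S)),
\]
where $S$ runs over the other clusters. Given $\mathcal K$, the spins in $B_\ell\setminus\mathcal K$ have free boundary condition. By Griffiths' inequality,
\begin{equation}\label{eq:minus}
\av{s_x}^-_\ell\ge\av{s_x}^0_{\ell'}-2\,\mathbb P(\mathcal K\cap B_{\ell'}\ne\emptyset).
\end{equation}
Let $k_y=\mathbb P(y\in\mathcal K)$ and $v(q)=\sum_{y\in B_q}r_yk_y$. Given the other edges, $yz$ is open with probability at most $1-e^{-2J_{yz}}\le2\beta r_z$. Considering the first edge of an open path from $y$ to the boundary, we get
\begin{equation}\label{eq:ky}
k_y\le2\beta\sum_{z\sim y}r_zk_z\qquad(y\in B_{\ell-1}).
\end{equation}

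Fix $1\le q\le\ell-2$. Let $\Gamma$ be the set of open edges that leave $B_q$ and have their endpoints in $\mathcal K$. Closing them detaches $\mathcal K\cap B_q$ from the boundary. Each new cluster $S$ has weight at least $e^{hr(S)}$, so
\[
W(\gamma\setminus\Gamma)\ge W(\gamma)\,e^{2hr(\mathcal K\cap B_q)-2\beta|\Gamma|}.
\]
The pair $(\gamma\setminus\Gamma,\Gamma)$ determines $\gamma$. Summing over $\gamma$ with the additional factor $e^{-\sqrt\ell|\Gamma|}$ gives
\[
\EE\exp\big(2hr(\mathcal K\cap B_q)-(2\beta+\sqrt\ell)|\Gamma|\big)\le\exp\big(C\ell^de^{-\sqrt\ell}\big).
\]
By \eqref{eq:ky}, we have $\EE|\Gamma|\le\sum_{y\in B_{q+1}\setminus B_q}k_y\le4d\beta\,(v(q+2)-v(q-1))$. Jensen's inequality now yields
\[
v(q-1)\le v(q)\le C\sqrt\ell\,\big(v(q+2)-v(q-1)\big)+C\ell^de^{-\sqrt\ell}.
\]
Thus $v(q-1)\le(1-c/\sqrt\ell)\,v(q+2)+C\ell^de^{-\sqrt\ell}$. We iterate this about $\ell/6$ times, starting from $v\le|B_\ell|$, and find that $v(\ell'+1)$ is negligible. By \eqref{eq:ky}, the probability in \eqref{eq:minus} is at most $4d\beta\,v(\ell'+1)$.
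\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:1}]
Proposition \ref{prop:trans} controls the first layer. Proposition \ref{prop:sign} and Lemma \ref{lem:mono} control the second. So $\rho_N$ is layered mixing. Proposition \ref{prop:crit} gives \eqref{eq:AT}, and hence \eqref{eq:LSI}.
\end{proof}

\section{Zero magnetic field, Proof of Theorem \ref{theo:2}}\label{sec:zero}

\subsection{Splitting the components}
Let $h=0$ and $2\le n\le4$. Split $[n]$ into $\{1,\dots,\lceil n/2\rceil\}$ and its complement, and split each part with two elements into singletons. We call all these sets, including $[n]$, \emph{groups}. For a group $I$, let $\sigma^I_y\in\RR^I$ be the projection of $\sigma_y$, and let $r_y^I$ be its length. A split $I=I'\cup I''$ defines an angle $t_y$ by
\[
r^{I'}_y=r^I_y\cos t_y,\qquad r^{I''}_y=r^I_y\sin t_y ,
\]
and a singleton defines a sign. Our layers are the $n-1$ angles, starting with the split of $[n]$, followed by the $n$ signs. They are independent under the uniform measure, and of the types treated in Lemma \ref{lem:mono}.

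Consider the layer that belongs to a group $I$. Given all earlier layers, the vectors $\sigma^I_y$ form an $\mathcal O(|I|)$-model on $\TT$ whose spins have the prescribed lengths $r=r^I$. For $i\in I$, let $\av\cdot^{I,r}_i$ be this model in $B=B_\ell(x)$ with all boundary spins equal to $e_i$. Put
\[
M_I(r)=\av{\sigma_x^i}^{I,r}_i ,
\]
which does not depend on $i$. If $|I|\le2$, then $M_I$ is increasing in $r$ by the Griffiths--Ginibre inequality.

For a split $I=I'\cup I''$, choose $i'\in I'$ and $i''\in I''$. Let $\pi^-$ and $\pi^+$ be the laws of $(t_y)_{y\in B}$ under $\av\cdot^{I,r}_{i'}$ and $\av\cdot^{I,r}_{i''}$, respectively.

\begin{lemm}\label{lem:split}
The measures $\pi^\pm$ are FKG measures. Consider the model of $I$ on a torus, or on a box with free boundary condition, that contains $B_{\ell+1}(x)$. Let $\pi$ be the law of $(t_y)_{y\in B}$ given the angles outside $B$. Then $d\pi/d\pi^-$ and $d\pi^+/d\pi$ are increasing.
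\end{lemm}

\begin{proof}
Given $t$, the vectors $\sigma^{I'}$ and $\sigma^{I''}$ are independent models with at most two components. Under $\av\cdot^{I,r}_{i'}$, the first has boundary condition $e_{i'}$ and the second has free boundary condition. Under $\av\cdot^{I,r}_{i''}$, the roles are exchanged. In all cases, the density of $t$ is proportional to the product $Z'(r\cos t)\,Z''(r\sin t)$ of the two partition functions.

By the Griffiths--Ginibre inequality, $\log Z'$ and $\log Z''$ have non-negative mixed second derivatives in the lengths. Since $\cos$ and $\sin$ are monotone on $[0,\frac\pi2]$, the same holds in the variables $t$. This is the FKG property.

Let $\xi'_y$ and $\xi''_y$ be the directions of $\sigma^{I'}_y$ and $\sigma_y^{I''}$. The derivative of the logarithm of the density with respect to $t_y$ is
\[
\beta r_y\sum_{z\sim y}\Big(\cos t_y\,\EE\big(\xi''_y\cdot\sigma^{I''}_z\,\big|\,t\big)-\sin t_y\,\EE\big(\xi'_y\cdot\sigma^{I'}_z\,\big|\,t\big)\Big).
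\]
By the same inequality, each of these expectations is smallest for the free boundary condition on $B$ and largest for the constant one. The derivative is therefore smallest for $\pi^-$ and largest for $\pi^+$.
\end{proof}

\subsection{Decay of the magnetization}
\begin{prop}\label{prop:mag}
If \emph{(a)} holds, then $\EE_{\rho_N}M_I(r^I)\le Ce^{-c\ell}$ for every group $I$.
\end{prop}

\begin{proof}
For a split of $I$, the function $M_{I''}(r\sin t)$ is increasing in $t$. By Lemma \ref{lem:split},
\[
\EE\big(M_{I''}(r^{I''})\,\big|\,r^I=r\big)\le\EE_{\pi^+}M_{I''}(r\sin t)=\av{\sigma^{i''}_x}^{I,r}_{i''}=M_I(r).
\]
The same bound holds for $I'$, using $\pi^-$. It therefore suffices to treat $I=[n]$, where $r\equiv1$. We follow \cite{AS}.

Write $\av\cdot$ for the model in $B$ with boundary spins $e_1$, and put $u(y)=\av{\sigma_y^1}$. Let $B_q(y)\subset B$. Rotate the spins of $B_q(y)$ in the plane of $e_1$ and $e_n$, and differentiate in the angle. Invariance of the uniform measure gives the Ward identity
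\begin{equation}\label{eq:ward}
u(y)=\beta\sum_{z,z'}\big(\av{\sigma^n_y\sigma^n_z\sigma^1_{z'}}-\av{\sigma^n_y\sigma^n_{z'}\sigma^1_z}\big),
\end{equation}
where the sum runs over the edges $zz'$ with $z\in B_q(y)$ and $z'\notin B_q(y)$.

Condition on the angles $t$ of the split of $[n]$. Then $\sigma^1$ and $\sigma^n$ are independent. The function $\av{\sigma^1_{z'}|t}$ is non-negative and decreasing in $t$. The function $\av{\sigma^n_y\sigma^n_z|t}=|I''|^{-1}\av{\sigma_y^{I''}\cdot\sigma_z^{I''}|t}$ is non-negative and increasing in $t$. The subtracted terms in \eqref{eq:ward} are thus non-negative, and the FKG inequality gives
\[
\av{\sigma^n_y\sigma^n_z\sigma^1_{z'}}\le\av{\sigma^n_y\sigma^n_z}\,u(z').
\]
Now compare with a large torus or free box centred at $y$. In that system the angles in $B$ dominate $\pi^-$, by Lemma \ref{lem:split}. Given the angles, the additional edges only increase the correlation of $\sigma^n$. Passing to the limit gives $\av{\sigma^n_y\sigma^n_z}\le G(z-y)$, where $G$ is the summable two-point function from (a).

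Choose $q\ge1$ such that $d\beta\sum_{\dist(0,z)=q}G(z)\le\frac12$. Then \eqref{eq:ward} gives $u(y)\le\frac12\max_{B_{q+1}(y)}u$. By iteration, $u(x)\le Ce^{-c\ell}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:2}]
Assume (a). We apply Lemma \ref{lem:mono} to the layer of each group $I$, and first show that
\begin{equation}\label{eq:omega}
r_x^2\,\omega\le CM_I(r).
\end{equation}
For a singleton, $\pi^\pm$ are the Ising measures with boundary spins $\pm1$, and $r_x\omega=2M_I(r)$.

For a split, we take $\pi^\pm$ from Lemma \ref{lem:split}. Let $i\ne k$ be elements of $I$, and put $a^\pm=(e_i\pm e_k)/\sqrt2$. Under $\av\cdot=\av\cdot^{I,r}_i$, condition on everything except the signs of the $\sigma_y\cdot a^-$. These signs form an Ising ferromagnet with a non-negative boundary field. So $\sigma_x\cdot a^-$ has non-negative conditional expectation, and
\[
\big|\av{(\sigma^i_x)^2-(\sigma^k_x)^2}\big|=2\big|\av{(\sigma_x\cdot a^+)(\sigma_x\cdot a^-)}\big|\le2\av{\sigma_x\cdot a^-}=\sqrt2\,M_I(r).
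\]
For both boundary conditions, the second moment of every component is therefore within $CM_I(r)$ of $r_x^2/|I|$. Since $r_x^2\sin^2t_x=|\sigma_x^{I''}|^2$, this proves \eqref{eq:omega}.

The law of $\sigma_x$ has a bounded density, so $\mathbb P(r^I_x<s)\le Cs$. As $\omega\le2$, we obtain $\EE\omega\le Cs+Cs^{-2}\,\EE M_I(r^I)$ for every $s>0$. By Proposition \ref{prop:mag}, a suitable choice of $s$ makes this negligible. Thus $\rho_N$ is layered mixing, and Proposition \ref{prop:crit} gives (d).

We have seen that (d) implies (c). The test function $\sum_x\sigma^1_x$ has variance $N^d\chi_N/n$, and gives $\lambda_N\le n/(\beta\chi_N)$. So (c) implies (b). Finally, two-point functions are non-negative, as one sees by conditioning on all $|\sigma^i_y|$ and applying Griffiths' inequality. By Fatou's lemma, $\liminf\chi_N<\infty$ implies (a). This closes the cycle, and shows that $\chi_N\to\infty$ if (a) fails.
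\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In both cases we have proved layered mixing, and hence \eqref{eq:AT}. Apply Lemma \ref{lem:infl} with $A=\emptyset$, $D=B_\ell(0)$ and $N$ large. It shows that the law on $B_\ell(0)$ depends only negligibly on the boundary condition outside $B_{\ell+R}(0)$. The Gibbs measure on $\ZZ^d$ is therefore unique. The measures $\rho_N$ converge to it locally, and \eqref{eq:LSI} passes to the limit.
\end{proof}

\appendix
\section{Zeros of the partition function}

\begin{prop}\label{prop:LY}
Let $n\ge2$. On a finite set of sites, let $J_{yz}\ge0$, $r_y\ge0$, and $b_y\in\RR^n$ with $b_y^1\ge0$. Let the $\xi_y$ be independent, each uniform either on $\mathbb S^{n-1}$ or on $\{\pm e_1\}$. Let $f$ be $\xi^i_y$ or $\xi^1_y\xi^1_z$, and let $0\le\lambda<1$. Then, for $\Re h>0$,
\[
\EE\Big[(1+\lambda f)\exp\Big(\sum_{y,z}J_{yz}\,\xi_y\cdot\xi_z+\sum_y(hr_ye_1+b_y)\cdot\xi_y\Big)\Big]\ne0 .
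\]
\end{prop}

We extend the product $z\cdot z'$ bilinearly to $\CC^n$. On the real subspace
\[
V=\{a\in\CC^n:\ a^1\in\RR,\ a^\perp\in i\RR^{n-1}\}
\]
it is a Lorentz form, and $\CC^n=V\oplus iV$. Let $\Omega=\{a\in V:a\cdot a>0,\ a^1>0\}$ be the forward cone. The tube $\Omega+iV$ is the domain used for two components in \cite{LS}. Define
\[
\Sigma=\{\sigma\in\CC^n:\sigma\cdot\sigma=1\},\qquad\mathcal D=\Sigma\cap(\Omega+iV),\qquad\Sigma_0=\Sigma\cap iV .
\]
The set $\mathcal D$ is open in $\Sigma$ and contains the open upper hemisphere. A non-zero vector of $V$ that is orthogonal to an element of $\Omega$ has negative square. This has two consequences.

First, $z\cdot z\notin(-\infty,0]$ for $z\in\Omega+iV$. It follows that
\begin{equation}\label{eq:ray}
\sigma\cdot\sigma'\notin(-\infty,-1]\qquad\text{for }\sigma\in\mathcal D,\ \ \sigma'\in\Sigma\cap(\overline\Omega+iV).
\end{equation}
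Indeed, if $\sigma\cdot\sigma'=-c$ with $c\ge1$, then $z=\sigma+c\sigma'$ lies in the tube and $z\cdot z=1-c^2\le0$.

Second, $\mathcal D$ is a union of strips. Let $\nu\in\Sigma_0$ and $\tau\in\Omega$ satisfy $\tau\cdot\tau=1$ and $\tau\cdot\nu=0$. The curve
\begin{equation}\label{eq:curve}
\gamma(\theta)=\nu\cos\theta+\tau\sin\theta
\end{equation}
maps the strip $0<\Re\theta<\pi$ into $\mathcal D$, and its boundary into $\Sigma_0$. Every point $a+ib$ of $\mathcal D$, with $a,b\in V$, lies on such a curve, because $a\cdot b=0$ and $a\cdot a-b\cdot b=1$. In particular, $\mathcal D$ is connected.

We identify a polynomial function on $\Sigma$ with its restriction to $\mathbb S^{n-1}$. The spherical Laplacian $\Delta$ then acts on the polynomials of degree at most $k$.

\begin{lemm}\label{lem:heat}
If a polynomial $F$ has no zero in $\mathcal D$, then neither has $F_t=e^{t\Delta}F$, for any $t\ge0$.
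\end{lemm}

\begin{proof}
\emph{Step 1: Compactification.}
Write $F=\sum_{j\le k}Y_j$ with $Y_j$ harmonic and homogeneous of degree $j$, where $k\ge1$. Put $\widehat F(s,\sigma)=\sum_js^{k-j}Y_j(\sigma)$. The cone
\[
\widehat{\mathcal D}=\big\{(s,\sigma)\in\CC^{n+1}\setminus\{0\}:\ \sigma\cdot\sigma=s^2,\ \ |\sigma^\perp|^2\le|s|^2+|\sigma^1|^2,\ \ \Re(\sigma^1\bar s)\ge0\big\}
\]
is compact modulo scalars. For $\sigma=a+ib\in\Sigma$ we have $1+|\sigma^1|^2-|\sigma^\perp|^2=2a\cdot a$. So $\mathcal D$ is the part of the slice $s=1$ where both inequalities are strict. For $0<r<1$, the map
\[
T_r(s,\sigma^1,\sigma^\perp)=\big(s+r\sigma^1,\ \sigma^1+rs,\ \sqrt{1-r^2}\,\sigma^\perp\big)
\]
preserves the equation $\sigma\cdot\sigma=s^2$. On $\widehat{\mathcal D}$ it makes both inequalities strict, by direct expansion. Hence the slice $s=1$ of $\widehat{\mathcal D}$ is $\overline{\mathcal D}$, and $\widehat F\circ T_r$ has no zero on $\widehat{\mathcal D}$. Also $\widehat F\circ T_r\to\widehat F$ as $r\to0$. The heat flow is injective, so $F_t$ does not vanish identically on $\mathcal D$. By Hurwitz's theorem, it suffices to treat the case where $\widehat F$ has no zero on $\widehat{\mathcal D}$.

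Suppose that $\widehat F_t$ first has a zero on $\widehat{\mathcal D}$ at time $t_0$. The heat flow multiplies $\widehat F(0,\sigma)=Y_k(\sigma)$ by a positive constant, so no zero has $s=0$. For the same reason, $|F_t(\sigma)|\to\infty$ as $\sigma\to\infty$ in $\overline{\mathcal D}$, uniformly for $t\le t_0$. Thus $m(t)=\min_{\overline{\mathcal D}}|F_t|$ is Lipschitz on $[0,t_0]$, and $m(t_0)=0$. For $t<t_0$, the minimum principle on the strips \eqref{eq:curve} shows that the minimum is attained at some $\nu\in\Sigma_0$. We will show that
\begin{equation}\label{eq:key}
\Re\frac{\Delta F_t(\nu)}{F_t(\nu)}\ge-\frac k2 .
\end{equation}
Then $m'\ge-km/2$ almost everywhere, which contradicts $m(t_0)=0$.

\smallskip\noindent\emph{Step 2: Proof of \eqref{eq:key}.}
Write $F$ for $F_t$, and let $\ell(v)=\partial_vF(\nu)/F(\nu)$ for $v$ orthogonal to $\nu$. Since $\nu$ minimizes $|F|$ on $\Sigma_0$, the linear form $\ell$ is imaginary on $iV\cap\nu^\perp$. It is therefore real on the Lorentz space $V\cap\nu^\perp$.

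Choose $\tau$ as in \eqref{eq:curve}, and complete it to an orthonormal basis $\tau,\nu_2,\dots,\nu_{n-1}$ of $\nu^\perp$ with $\nu_j\in\Sigma_0$. The Laplacian is invariant under the complex orthogonal group. So $\Delta F(\nu)$ is the sum of the second derivatives of $F$ at $\theta=0$ along $\gamma$ and along the curves $\nu\cos\theta+\nu_j\sin\theta$.

For real $\theta$, the latter curves lie in $\Sigma_0$. Along them, $\Re(\log F)''\ge0$ at $\theta=0$, and hence
\begin{equation}\label{eq:space}
\Re(F''/F)\ge-|\ell(\nu_j)|^2 .
\end{equation}
The function $F\circ\gamma$ is a trigonometric polynomial. Its extreme coefficients $2^{-k}\widehat F(0,\nu\mp i\tau)$ do not vanish, and it has no zero with $0\le\Re\theta\le\pi$. Therefore
\[
F(\gamma(\theta))=c\prod_{j=1}^{2k}\sin\frac{\theta-\theta_j}2,\qquad-\pi<\Re\theta_j<0,
\]
for some complex $c\neq0$. The numbers $v_j=\frac12\cot(-\theta_j/2)$ have positive real part, and their sum $\ell(\tau)$ is real. Along $\gamma$ we obtain, at $\theta=0$,
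\begin{equation}\label{eq:time}
\Re\frac{F''}F=\Big(\sum_j\Re v_j\Big)^2-\sum_j\Re(v_j^2)-\frac k2\ge-\frac k2 .
\end{equation}
We have also shown that $\ell(\tau)>0$ for every choice of $\tau$. Thus $\ell(v)=u\cdot v$ for some $u\in\overline\Omega\cap\nu^\perp$, and
\[
\sum_j|\ell(\nu_j)|^2=(u\cdot\tau)^2-u\cdot u .
\]
The infimum of the right-hand side over $\tau$ is zero. Adding \eqref{eq:space} and \eqref{eq:time}, and optimizing over $\tau$, gives \eqref{eq:key}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:LY}]
We let all $\xi_y$ range over the sphere. At the sites where $\xi_y$ should be $\pm e_1$, we insert the normalized weight $c_l(\xi^1_y)^{2l}$. We also replace each of the factors
\[
e^{J_{yz}\xi_y\cdot\xi_z},\qquad e^{b_y\cdot\xi_y},\qquad e^{hr_y\xi^1_y}
\]
by its approximation $(1+(\,\cdot\,)/k)^k$, with $k$ large. The integrand is then a polynomial in $h$ and the $\xi_y$. It has no zero when $\Re h>0$ and all $\xi_y$ lie in $\mathcal D$. This follows from \eqref{eq:ray}, and from the fact that $\Re\xi^1_y>0$, since a product of two numbers with positive real part is not in $(-\infty,0]$.

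By Lemma \ref{lem:heat}, applying $e^{t\Delta}$ in one variable $\xi_y$ preserves the absence of zeros. As $t\to\infty$, the result converges locally uniformly to the integral over $\xi_y$. This integral is positive when $h>0$ is small and the remaining spins lie in the open upper hemisphere. By Hurwitz's theorem, it has no zero. We integrate out all spins in this way. Finally, we let $k\to\infty$ and then $l\to\infty$. Both limits are positive for real $h>0$, so Hurwitz's theorem applies to each of them.
\end{proof}

\begin{thebibliography}{EEGP}

\bibitem[AS]{AS} M.~Aizenman and B.~Simon, \emph{Local Ward identities and the decay of correlations in ferromagnets}, Comm. Math. Phys. 77 (1980), 137--143.

\bibitem[AKV]{AKV} N.~Anari, F.~Koehler and T.-D.~Vuong, \emph{Trickle-down in localization schemes and applications}, STOC 2024.

\bibitem[BB]{BB} R.~Bauerschmidt and T.~Bodineau, \emph{A very simple proof of the LSI for high temperature spin systems}, J. Funct. Anal. 276 (2019).

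\bibitem[BD]{BD} R.~Bauerschmidt and B.~Dagallier, \emph{Log-Sobolev inequality for near critical Ising models}, arXiv:2202.02301.

\bibitem[BM]{BM} S.~Becker and A.~Menegaki, \emph{Spectral gap in mean-field $\mathcal O(n)$-model}, arXiv:1909.12241.

\bibitem[CC]{CC} M.~Campbell and L.~Chayes, \emph{The isotropic $O(3)$ model and the Wolff representation}, J. Phys. A 31 (1998).

\bibitem[CMS]{CMS} P.~Caputo, F.~M\"unch and J.~Salez, \emph{Entropy and curvature: beyond the Peres--Tetali conjecture}, arXiv:2401.17148.

\bibitem[CR]{CR} N.~Crawford and W.~Ruszel, \emph{Random field induced order in two dimensions}, arXiv preprint (2021).

\bibitem[DL]{DL} L.~D'Alimonte and P.~Lammers, \emph{Free energy analyticity of the disordered XY model and Debye screening in the 2D Coulomb gas}, arXiv:2603.28734.

\bibitem[DSS]{DSS} J.~Ding, J.~Song and R.~Sun, \emph{A new correlation inequality for Ising models with external fields}, arXiv:2107.09243.

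\bibitem[Du]{Du} F.~Dunlop, \emph{Correlation inequalities for multicomponent rotators}, Comm. Math. Phys. 49 (1976), 247--256.

\bibitem[EEGP]{EEGP} A.~El~Alaoui, R.~Eldan, R.~Gheissari and A.~Piana, \emph{Fast relaxation of the random field Ising dynamics}, arXiv:2311.06171.

\bibitem[FR]{FR} J.~Fr\"ohlich and P.-F.~Rodriguez, \emph{On cluster properties of classical ferromagnets in an external magnetic field}, J. Stat. Phys. 166 (2017).

\bibitem[Ge]{Ge} H.-O.~Georgii, \emph{Gibbs Measures and Phase Transitions}, 2nd ed., De Gruyter, 2011.

\bibitem[Gi]{Gi} J.~Ginibre, \emph{General formulation of Griffiths' inequalities}, Comm. Math. Phys. 16 (1970), 310--328.

\bibitem[HS]{HS} R.~Holley and D.~Stroock, \emph{Logarithmic Sobolev inequalities and stochastic Ising models}, J. Stat. Phys. 46 (1987).

\bibitem[KR]{KR} S.~Karlin and Y.~Rinott, \emph{Classes of orderings of measures and related correlation inequalities I}, J. Multivariate Anal. 10 (1980).

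\bibitem[Ko]{Ko} Y.~Kozitsky, \emph{The Lee--Yang property of isotropic vector ferromagnets and lattice fields}, arXiv:2603.18675.

\bibitem[LL]{LL} J.~Leake and A.~Li, \emph{Beyond the Bochner method: optimal spectral gaps for block dynamics of spin systems like the $O(N)$ model}, arXiv:2611.05228.

\bibitem[LS]{LS} E.~H.~Lieb and A.~D.~Sokal, \emph{A general Lee--Yang theorem for one-component and multicomponent ferromagnets}, Comm. Math. Phys. 80 (1981), 153--179.

\bibitem[MO]{MO} F.~Martinelli and E.~Olivieri, \emph{Approach to equilibrium of Glauber dynamics in the one phase region I}, Comm. Math. Phys. 161 (1994).

\bibitem[PL]{PL} O.~Penrose and J.~L.~Lebowitz, \emph{On the exponential decay of correlation functions}, Comm. Math. Phys. 39 (1974).

\bibitem[SZ]{SZ} D.~Stroock and B.~Zegarli\'nski, \emph{The equivalence of the logarithmic Sobolev inequality and the Dobrushin--Shlosman mixing condition}, Comm. Math. Phys. 144 (1992).

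\bibitem[YK]{YK} C.~Yin and V.~Khemani, \emph{Fast mixing and thermal phases from strong decay of correlations}, arXiv:2611.17433.

\end{thebibliography}

\end{document}
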